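\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\BG}{BG}
\DeclareMathOperator{\MCP}{MCP}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Bx}{Box}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Fractal spaces with the measure contraction property]
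{Fractal spaces with\\ the measure contraction property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete Riemannian manifolds that satisfy a fixed
infinitesimal Bishop-Gromov condition, the measure contraction property
$\MCP(0,N)$, and converge to an Ahlfors regular space of non-integer
dimension. The limit satisfies $\MCP(0,N)$, is non-branching and
infinitesimally Hilbertian, and has no normed space or Carnot group
among its tangent cones. Every non-integer greater than $15$ occurs as
the dimension. We also obtain a limit in which the dimensions of the
tangent cones at each point fill an interval.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

The aim of this paper is to construct fractal spaces whose Ricci
curvature is nonnegative in the sense of volume comparison.
Kuwae and Shioya \cite{KS} used an infinitesimal Bishop-Gromov
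inequality as a substitute for a lower Ricci curvature bound on a
weighted Alexandrov space. In the nonnegative case they proved that a
straight line splits the space topologically, and asked whether it does
so isometrically. For Ricci limit spaces, the isometric splitting is the
source of the structure theory. A larger question therefore lies behind
theirs: how regular does the volume comparison force a space to be?
We show that it does not even force the dimension of the measure to be
an integer.

We first recall the condition. Let $(X,d)$ be a proper geodesic space,
$\mu$ a Radon measure on $X$ with full support, and $N>1$ a real number.

\medskip
{\bf Measure Contraction Property $\MCP(0,N)$:}
For every $p\in X$ and every Borel set $E$ with $0<\mu(E)<\infty$, there
is a probability measure $\Pi$ on the minimal geodesics
$\sigma:[0,1]\to X$ issuing from $p$ such that the law $\Pi_t$ of
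$\sigma(t)$ satisfies
\[
\Pi_1=\frac{\mu|_E}{\mu(E)}\qquad\text{and}\qquad
t^N\,\Pi_t\le\frac{\mu}{\mu(E)}\quad\text{for $0<t\le1$}.
\]

\medskip
On an Alexandrov space, and in particular on a complete Riemannian
manifold, this is equivalent to the condition $\BG(0,N)$ of \cite{KS}.
It goes back to \cite[Appendix 2]{CC1} and \cite[\S5.I$_+$]{Gr}, and the
above form is due to Ohta \cite{Oh} (see also \cite{St}).
For the volume of an $n$-dimensional Riemannian manifold, $\MCP(0,n)$
means $\Ric\ge0$. For $N>n$ the condition is weaker. It holds with $N=5$
for left-invariant Riemannian metrics on the Heisenberg group
\cite{Ri,Le}, which contain lines and do not split isometrically. It
also holds for the sub-Riemannian Heisenberg group \cite{Ju} and for all
sub-Riemannian Carnot groups of step two \cite{BR}.
A structure theory for $\MCP$ must therefore admit Carnot groups,
besides normed spaces, as local models. All of these have integer
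Hausdorff dimension. To our knowledge, in every example known so far the
tangent cone at almost every point is unique, and then it is one of
these models by a theorem of Le Donne \cite{LD}.

Our main theorem shows that this picture is false in general, even for
limits of smooth Riemannian manifolds. We write $\Lb^n$ for the Lebesgue
measure and $B(p,r)$ for the open metric ball.

\begin{thm}[Fractal Limit Theorem] \label{thm:main}
Let $n\ge4$ be an integer, let
\[
\frac{11n-17}{4}<Q_-\le Q_+<3n-5,
\]
and let $V:(0,\infty)\to(0,\infty)$ be any function with $V(1)=1$ and
\[
(R/r)^{Q_-}\le V(R)/V(r)\le(R/r)^{Q_+}\qquad\text{for $0<r\le R$}.
\]
Then there are numbers $N$ and $C$, depending only on $n$ and $Q_\pm$,
and a proper geodesic distance $d$ on $\R^n$ inducing the usual
topology, such that $X=(\R^n,d,\Lb^n)$ has the following properties.
\begin{enumerate}
\item $C^{-1}V(r)\le\Lb^n(B(p,r))\le C\,V(r)$ for all $p\in X$ and
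$r>0$.
\item $X$ satisfies $\MCP(0,N)$. It is a pointed measured
Gromov-Hausdorff limit of complete smooth $n$-dimensional Riemannian
manifolds, with renormalized volume measures, that satisfy $\MCP(0,N)$.
\item $X$ is non-branching and infinitesimally Hilbertian.
\item Every tangent cone of $X$, at every point, has Hausdorff dimension
in $[Q_-,Q_+]$. It contains a straight line, but is not isometric to a
product $X'\times\R$.
\end{enumerate}
\end{thm}

For $n=4$ the admissible exponents are those between $27/4$ and $7$.
Taking $V(r)=r^Q$ leads to the following.

\begin{cor} \label{cor:dim}
Let $27/4<Q<7$, or let $Q$ be any non-integer greater than $15$.
For some $N$ there is an Ahlfors $Q$-regular, non-branching,
infinitesimally Hilbertian $\MCP(0,N)$ space which is a limit of
Riemannian manifolds satisfying $\MCP(0,N)$. None of its tangent cones
is bi-Lipschitz equivalent to a normed space or a Carnot group.
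\end{cor}

Let us compare this with earlier work. Ricci limit spaces and
$\RCD(K,N)$ spaces are rectifiable, and almost all of their points have
the same Euclidean tangent cone \cite{CC1,CC3,CN,MN,BS}. Their Hausdorff
dimension can be a non-integer, as Pan and Wei \cite{PW} discovered, but
only on account of a singular set of measure zero. The $\MCP$ spaces of
Ketterer and Rajala \cite{KR} consist of pieces of different integer
dimensions. Magnabosco, Mondino and Rossi \cite{MMR} proved
rectifiability theorems under the assumption that tangent cones are
unique almost everywhere. Li \cite{Li} recently removed this assumption
for $\MCP(K,N)$ spaces of finite upper $N$-density. In particular, if an
$\MCP(K,N)$ space is Ahlfors $Q$-regular with $Q=N$, then $Q$ is an
integer. By Corollary \ref{cor:dim} this fails without the hypothesis
$Q=N$.

Ahlfors regular spaces of non-integer dimension with a Poincar\'e
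inequality are well known (see e.g.~\cite{La}). The closest predecessors
of our spaces are the non-smooth sub-Riemannian manifolds with these
properties found by Eriksson-Bique and Le Donne \cite{EL}. Those
properties are bi-Lipschitz invariant. The measure contraction property
is instead a bound on second derivatives of distance functions, and the
difficulty is to reconcile it with roughness at all points and scales.

The idea of the proof is as follows. As in Montgomery's work \cite{Mo},
we attach extra coordinates to the plane which record the area and the
magnetic flux enclosed by a curve. Our magnetic field $F$ is only
H\"older continuous, and this produces the fractional dimension.
It oscillates along every segment, so that there are no abnormal curves
at any scale. Absence of abnormal curves is the classical source of
semiconcavity of the distance \cite{CR}, from which Rifford \cite{Ri}
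derived $\MCP$ for ideal Carnot groups by means of dilations. We follow
his scheme with a compact family of spaces in place of a single group.
The obstacle is that the second variation contains the derivative $DF$,
which is unbounded. The essential point is to choose $F$ so that the
\emph{integral} of $DF$ is bounded along \emph{every} arc of bounded
length and curvature (Proposition \ref{prop:field}(4)). We achieve this
by a random choice of signs, in a smooth variant of Kolountzakis'
construction of checkerboards of small discrepancy along segments
\cite{Ko}. The gain of a derivative is similar in spirit to the
regularization by noise of \cite{CG}, where it is the curve that is
irregular.

The freedom in $V$ shows that tangent cones may be non-unique
everywhere, in a strong sense.

\begin{cor} \label{cor:tangent}
Let $n$ and $Q_\pm$ be as in Theorem \ref{thm:main}. There is a space
with the properties {\rm(2)} and {\rm(3)} which has, at every point and
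for every $Q\in[Q_-,Q_+]$, an Ahlfors $Q$-regular tangent cone.
\end{cor}

The phenomenon is also visible on a single smooth manifold.

\begin{cor} \label{cor:mfd}
Let $n\ge4$ and $(11n-17)/4<Q<3n-5$. There is a complete Riemannian
metric of bounded sectional curvature on $\R^n$ whose volume satisfies
$\MCP(0,N)$ for some $N$, and
\[
C^{-1}r^Q\le\vol B(p,r)\le Cr^Q
\]
for a constant $C$, all points $p$ and all $r\ge1$.
\end{cor}

Under $\Ric\ge0$ such uniform growth forces $Q$ to be an integer,
because an asymptotic cone has a Euclidean tangent cone \cite{CC1}.

\begin{rem}
(1) The number $N$ comes from a compactness argument and is not
explicit. We do not claim that the ranges of $Q$ are optimal. For $n=4$
the upper end $Q=7$ corresponds to a linear field $F$, that is, to the
Engel group, which satisfies no $\MCP(K,N)$ by Borza and Rizzi
\cite{BoR}.

(2) The spaces of Theorem \ref{thm:main} split topologically along each
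straight line, in agreement with \cite{KS}, and the splitting even
preserves the measure (Proposition \ref{prop:line}). Thus a splitting
of this kind, even in all tangent cones, does not yield a structure
theory.

(3) We make no assertion about the stronger curvature-dimension
condition $\CD(K,N)$, which excludes all non-abelian Carnot groups
\cite{SF}.
\end{rem}

\section{Preliminaries} \label{sec:prelim}

Let $(X,d)$ be a proper geodesic space with a Radon measure $\mu$.
Minimal geodesics are parametrized with constant speed, and a
\emph{straight line} is an isometric embedding of $\R$. We call $X$
\emph{non-branching} if two unit speed minimal geodesics $[0,T]\to X$
coincide whenever they agree on $[0,t_0]$ for some $t_0>0$.
It is \emph{Ahlfors $Q$-regular} if $\mu(B(p,r))/r^Q$ lies between two
positive constants for all $p$ and $r$. A \emph{tangent cone} at $p$ is
a pointed Gromov-Hausdorff limit of $(X,d/r_i,p)$ with $r_i\to0$.

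For a Lipschitz function $f$ put
$\lip f(p):=\limsup_{q\to p}|f(q)-f(p)|/d(p,q)$.
The \emph{Cheeger energy} is the lower semi-continuous envelope in
$L^2(\mu)$ of the functional $\int(\lip f)^2d\mu$ on compactly supported
Lipschitz functions. The space is \emph{infinitesimally Hilbertian} if
this energy is a quadratic form.

On a Riemannian manifold we put $\Delta:=\divv\nabla$ and
$r_p:=d(p,\cdot)$, and denote the cut locus of $p$ by $\Cut_p$.
The next two lemmas are standard (cf.~\cite{Oh}).

\begin{lem} \label{lem:crit}
If a complete Riemannian manifold satisfies $\Delta(r_p^2/2)\le N$
outside $\Cut_p$ for every $p$, then its volume satisfies $\MCP(0,N)$.
\end{lem}

\begin{proof}
The volume density $\mathcal J(r,\xi)$ in polar coordinates at $p$
satisfies $\partial_r\log\mathcal J=\Delta r_p\le(N-1)/r$. Outside the
null set $\Cut_p$, the map $\exp_p(r\xi)\mapsto\exp_p(tr\xi)$ is
injective, and its Jacobian is
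$t\mathcal J(tr,\xi)/\mathcal J(r,\xi)\ge t^N$.
\end{proof}

Let $d_i$ and $d$ be proper geodesic distances on $\R^n$ inducing the
usual topology, and let $o$ be the origin. We write $d_i\to d$ if the
convergence is uniform on compact subsets of $\R^n\times\R^n$ and, for
each $R$, the $d_i$-balls $B(o,R)$ lie in a common compact set.
In this case $(\R^n,d_i,\Lb^n,o)$ converges to $(\R^n,d,\Lb^n,o)$ in the
pointed measured Gromov-Hausdorff sense.

\begin{lem} \label{lem:stab}
If $d_i\to d$ and each $(\R^n,d_i,\Lb^n)$ satisfies $\MCP(0,N)$, then so
does $(\R^n,d,\Lb^n)$.
\end{lem}

\begin{proof}
Fix $p$ and $E$, and let $\Pi^i$ be the corresponding measure for $d_i$.
By the Arzel\`a-Ascoli theorem, the minimal geodesics of all the $d_i$
from $p$ to a given compact set form a relatively compact family, and
their limits as $i\to\infty$ are minimal for $d$. As $\Pi^i_1$ does not
depend on $i$, the sequence $\Pi^i$ is tight. Any weak limit point has
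the required properties.
\end{proof}

For the rest of the paper we fix an integer $m\ge1$ and numbers
$3/4<\alpha\le\beta<1$, and set
\[
n:=m+3,\qquad\theta:=\alpha-1/4\in(1/2,3/4).
\]
The letters $C$ and $c$ stand for positive constants that depend only on
$m$, $\alpha$, $\beta$ and may change from line to line.

\begin{defn}[Gauge]
A \emph{gauge} is a function $\omega:[0,\infty)\to[0,\infty)$ with
$\omega(0)=0$, $\omega(1)=1$ and
\[
(R/r)^\alpha\le\omega(R)/\omega(r)\le(R/r)^\beta
\qquad\text{for $0<r\le R$}.
\]
\end{defn}

Gauges are continuous and increasing, satisfy
$r\le\omega(r)\le r^\alpha$ for $r\le1$, and form a compact set for
locally uniform convergence.

We denote by $J$ the rotation of $\R^2$ by $\pi/2$, and put
$\xi\wedge\eta:=\langle J\xi,\eta\rangle=\xi_1\eta_2-\xi_2\eta_1$.
The standard basis of $\R^m$ is $e_1,\dots,e_m$. We say that
$u_0,\dots,u_m\in\R^m$ are \emph{$\delta$-independent} if the matrix
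with columns $u_1-u_0,\dots,u_m-u_0$ has least singular value at least
$\delta$. Moving each point by at most $\delta/(4\sqrt m)$ leaves them
$\delta/2$-independent. If they are $c$-independent and $|u_k|\le C$,
then the square matrix with columns $(1,u_k)$, $0\le k\le m$, has an
inverse of norm at most $C$.

\section{Rough Magnetic Fields} \label{sec:field}

In this section we construct the field $F$. It is a lacunary sum of
rescaled copies of the following map.

\begin{prop} \label{prop:pattern}
There are a number $L\ge1$ and a smooth map $b:\R^2\to\R^m$, bounded
together with each of its derivatives, with the following properties.
\begin{enumerate}
\item Every segment of length $L$ contains points $x_0,\dots,x_m$ with
$b(x_0)=0$ and $b(x_k)=\pm e_k$ for $1\le k\le m$.
\item For every segment $I$, of length $|I|$, and for $i=1,2$,
\[
\Bigl|\int_I D^ib\;d\mathcal H^1\Bigr|\le C\,|I|^\theta .
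\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda$ be the lattice generated by two unit vectors $\xi_1,\xi_2$
making the angle $\pi/3$. Fix $0.45<\rho_1<\dots<\rho_m<0.5$ and a smooth
map $\phi:\R^2\to\R^m$ supported in $\{|x|<0.5\}$ and equal to $e_k$ on
$\{|x|=\rho_k\}$. We look for $b$ in the form
\begin{equation} \label{eq:form}
b=\sum_{\nu\in\Lambda}\pm\,\phi(\cdot-\nu).
\end{equation}
The summands have disjoint supports, so that each derivative is bounded
independently of the signs.

Property (1) holds for any signs. Indeed, the orthogonal projection of
$\Lambda$ along a given direction is dense, unless the direction is that
of a primitive vector $\nu\in\Lambda$, in which case it is a progression
of step $\sqrt3/(2|\nu|)$. Hence every line passes within
$\sqrt3/4<0.45$ of $\Lambda$. By the compactness of
$(\R^2/\Lambda)\times S^1$ there is $L\ge1$ such that every segment of
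length $L$ has a point at distance less than $0.45$ from some
$\nu\in\Lambda$. Such a segment meets the circles about $\nu$ of radii
$\rho_1,\dots,\rho_m$ and $0.5$, which gives (1).

We choose the signs block by block. Put $M_l:=2^{l(l+1)/2}$ for $l\ge0$,
so that $M_l=2^lM_{l-1}$. Starting from $b_0:=\phi$, define
\begin{equation} \label{eq:block}
b_l:=\sum_{0\le i,j<2^l}\tau_{ij}\,
b_{l-1}\bigl(\cdot-M_{l-1}(i\xi_1+j\xi_2)\bigr)
\end{equation}
with signs $\tau_{ij}$ that depend on $l$. Then $b_l$ is a sum as in
\eqref{eq:form} over the points $i\xi_1+j\xi_2$ with $0\le i,j<M_l$, and
is supported in the disc $U_l:=\{|x|\le2M_l\}$. Let $P_l$ be the least
number $\ge1$ that bounds the absolute values of the integrals, over all
segments, of all first and second partial derivatives of the components
of $b_l$. We claim that, given $b_{l-1}$, the signs can be chosen so that
\begin{equation} \label{eq:rec}
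P_l\le C\,l\,2^{l/2}P_{l-1}.
\end{equation}

Take the $\tau_{ij}$ independent and uniformly distributed. A segment
meets the supports of at most $C2^l$ terms of \eqref{eq:block}. By
Hoeffding's inequality, the integral of a given partial derivative over
a given segment exceeds $u\,2^{l/2}P_{l-1}$ in absolute value with
probability at most $2e^{-cu^2}$. It suffices to consider segments with
endpoints in $U_l$, and then the integral is a $CM_l$-Lipschitz function
of the endpoints. Up to an error $C$, we may thus take the endpoints
from an $M_l^{-1}$-net of $U_l$. This leaves at most
$CM_l^8\le C2^{8l^2}$ integrals. If $u$ is a large constant times $l$,
then with positive probability none of them exceeds the bound. This
proves \eqref{eq:rec}.

Iterating, we get $P_l\le C^{l+1}\,l!\,M_l^{1/2}$. Since $\theta>1/2$
and $\log M_l$ grows quadratically in $l$, it follows that
$P_l\le CM_{l-1}^\theta$ for $l\ge1$.

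The map $\tilde b_l:=\sum_{\nu\in\Lambda}b_l(\cdot-M_l\nu)$ has the form
\eqref{eq:form}. For each $j\le l$, it is a signed sum of the translates
of $b_j$ by $M_j\Lambda$. A segment $I$ with $M_{j-1}\le|I|\le M_j$
meets the supports of at most $C$ of these translates, so that the
integrals in (2) for $\tilde b_l$ are at most $CP_j\le C|I|^\theta$.
For $|I|\le1$ the estimate is trivial. We obtain $b$ as the limit of a
subsequence of $\tilde b_l$ along which the sign at each $\nu$
is eventually constant.
\end{proof}

Let $\mathcal P$ be the closure of the set of translates of $b$ in
$C^\infty_{\rm loc}$. It is compact and translation invariant, and its
elements satisfy Proposition \ref{prop:pattern} with the same constants.
The cancellation along segments passes to curves at the cost of half of
the gain.

\begin{lem} \label{lem:curve}
Let $b\in\mathcal P$, $0<s\le r$ and $K\ge0$. Let
$\gamma:[0,r]\to\R^2$ be a $C^2$ curve with
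\begin{equation} \label{eq:regular}
|\dot\gamma|\ge1/2,\qquad|\ddot\gamma|\le K/r.
\end{equation}
Then, for every interval $I\subset[0,r]$,
\[
\Bigl|\int_I Db(\gamma(t)/s)\,dt\Bigr|
\le C(1+K)\,r\,(s/r)^{(1-\theta)/2}.
\]
\end{lem}

\begin{proof}
Put $\ell:=\sqrt{rs}$ and divide $I$ into at most $2r/\ell$ intervals of
length at most $\ell$. Let $[t_0,t_0+T]$ be one of them, and write
$\gamma(t_0+t)=\gamma(t_0)+t\dot\gamma(t_0)+\zeta(t)$. Then
$\int_0^T|\dot\zeta|\,dt\le K\ell^2/r=Ks$. For $0\le t\le T$ and
$x\in\R^2$, set
\[
G(t,x):=\int_0^tDb\Bigl(\frac{\gamma(t_0)+u\dot\gamma(t_0)+x}{s}\Bigr)du.
\]
Proposition \ref{prop:pattern}(2) and $|\dot\gamma(t_0)|\ge1/2$ give
$|G|+s|D_xG|\le Cs^{1-\theta}\ell^\theta$. By the chain rule,
\[
\int_0^TDb(\gamma(t_0+t)/s)\,dt
=G(T,\zeta(T))-\int_0^TD_xG(t,\zeta(t))\,\dot\zeta(t)\,dt,
\]
which has norm at most $C(1+K)s^{1-\theta}\ell^\theta$. The sum over the
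intervals is at most $C(1+K)\,r\,(s/\ell)^{1-\theta}$, as asserted.
\end{proof}

A large constant $\lambda>1$, depending only on $m,\alpha,\beta$, is
fixed in the proof of Proposition \ref{prop:field}(3) below.

\begin{defn}[Datum, field]
A \emph{datum} $\D$ consists of a gauge $\omega$, a set
$S=\{s_0\lambda^j\mid j\in\Z\}$ with $s_0>0$, maps $b_s\in\mathcal P$
for $s\in S$, and a number $\ep\ge0$. Its \emph{field} is
\[
F(x):=\sum_{s\in S,\ s\ge\ep}\omega(s)\bigl(b_s(x/s)-b_s(0)\bigr),
\qquad x\in\R^2.
\]
\end{defn}

The term of index $s$ is at most $Cs^\alpha$ for $s\le1$ and at most
$Cs^{\beta-1}|x|$ for $s\ge1$. So the series converges locally
uniformly, at a rate independent of the datum. In particular, a field
with $\ep=0$ is the locally uniform limit of its \emph{truncations}, the
fields obtained by replacing $\ep$ with positive numbers tending to
zero.

\begin{prop} \label{prop:field}
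The field of any datum has the following properties.
\begin{enumerate}
\item $F(0)=0$ and $|F(x)-F(x')|\le C\omega(|x-x'|)$.
\item If $\ep>0$, then $F$ is smooth and
$|D^iF|\le C\omega(\ep)\ep^{-i}$ for $i=1,2$.
\item Every segment of positive length $r\ge L\lambda\ep$ contains
points $x_0,\dots,x_m$ such that $F(x_0),\dots,F(x_m)$ are
$c\,\omega(r)$-independent.
\item Let $\ep>0$, let $\gamma:[0,r]\to\R^2$ be a $C^2$ curve satisfying
\eqref{eq:regular}, and let $\psi:[0,r]\to\R^2$ be Lipschitz. Then, for
$0\le T\le r$,
\[
\Bigl|\int_0^TDF(\gamma)\,\psi\,dt\Bigr|
\le C(1+K)\,\omega(r)\Bigl(|\psi(0)|+\int_0^r|\dot\psi|\,dt\Bigr).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $r>0$, summing geometric series over $s\in S$ gives
\begin{equation} \label{eq:sums}
\sum_{s\le r}\omega(s)\le C\omega(r),\qquad
\sum_{s\ge r}\omega(s)s^{-i}\le C\omega(r)r^{-i}\quad(i\ge1).
\end{equation}
This implies (1) and (2).

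(3): Take $s\in S$ with $Ls\le r<L\lambda s$, so that $s\ge\ep$.
By Proposition \ref{prop:pattern}(1), a subsegment of length $Ls$
contains points $x_0,\dots,x_m$ at which the values of the term of index
$s$ are $\omega(s)$-independent. On this subsegment the sum of all other
terms oscillates by at most
\[
C'\omega(s)\sum_{j\ge1}\bigl(\lambda^{-j\alpha}+\lambda^{-j(1-\beta)}\bigr),
\]
where $C'$ does not depend on $\lambda$. We fix $\lambda$ so that this
is at most $\omega(s)/(4\sqrt m)$. Then the $F(x_k)$ are
$\omega(s)/2$-independent, and $\omega(s)\ge c\,\omega(r)$.

(4): Let $I\subset[0,r]$ be an interval. By \eqref{eq:sums}, the terms
with $s>r$ contribute at most $C\omega(r)$ to $\int_IDF(\gamma)\,dt$.
By Lemma \ref{lem:curve}, a term with $s\le r$ contributes at most
\[
C(1+K)\,\frac{\omega(s)}{s}\,r\,(s/r)^{(1-\theta)/2}
\le C(1+K)\,\omega(r)\,(s/r)^{(4\alpha-3)/8}.
\]
These bounds are summable since $\alpha>3/4$. Hence
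$|\int_IDF(\gamma)\,dt|\le C(1+K)\omega(r)$, and (4) follows by
integration by parts.
\end{proof}

\section{Metrics and Their Convergence} \label{sec:metric}

We now associate a metric space with each datum, and show that the
resulting family is closed under rescaling and under limits with
$\ep\to0$.

Write points of $\R^n$ as $(x,y,z)\in\R^2\times\R\times\R^m$. Define
$1$-forms on $\R^2$, with values in $\R$ and $\R^m$ respectively, by
\[
A^0:=\tfrac12(x_1\,dx_2-x_2\,dx_1),\qquad
A:=\Bigl(\int_0^1tF(tx)\,dt\Bigr)(x_1\,dx_2-x_2\,dx_1).
\]
We have $dA^0=dx_1\wedge dx_2$ and $dA=F\,dx_1\wedge dx_2$, and both
forms vanish in the radial direction. For $\ep>0$, Proposition
\ref{prop:field}(4) applied to the segment from $0$ to $x$ gives
$|\int_0^1t^2DF(tx)\,dt|\le C\omega(|x|)/|x|$. Therefore
\begin{equation} \label{eq:A}
|A(x)|\le C|x|\,\omega(|x|),\qquad|DA(x)|\le C\omega(|x|).
\end{equation}
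By truncation, $A$ is locally Lipschitz also for $\ep=0$.

\begin{defn}[Admissible curve]
A Lipschitz curve $\sigma=(\gamma,y,z):[0,T]\to\R^n$ is
\emph{admissible} if, almost everywhere,
\begin{equation} \label{eq:adm}
\dot y=A^0_\gamma(\dot\gamma)+\ep v,\qquad
\dot z=A_\gamma(\dot\gamma)+\ep vF(\gamma)+\ep\omega(\ep)w
\end{equation}
for bounded measurable $v:[0,T]\to\R$ and $w:[0,T]\to\R^m$. If $\ep=0$,
we take $v=0$ and $w=0$. We call $\gamma$ the \emph{projection} of
$\sigma$ and $(|\dot\gamma|^2+v^2+|w|^2)^{1/2}$ its \emph{speed}. The
curve is \emph{horizontal} if $v=0$ and $w=0$. Let $d(p,q)$ be the
infimum of the integral of the speed over admissible curves from $p$ to
$q$, and put $X_\D:=(\R^n,d,\Lb^n)$.
\end{defn}

If $\ep>0$, then $d$ is the distance of the smooth Riemannian metric
with the orthonormal frame
\begin{align*}
E_i&:=\partial_{x_i}+A^0_i\,\partial_y+\langle A_i,\partial_z\rangle
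\quad(i=1,2),\\
E_3&:=\ep\,(\partial_y+\langle F,\partial_z\rangle),\qquad
E_{3+k}:=\ep\omega(\ep)\,\partial_{z_k}\quad(1\le k\le m),
\end{align*}
where $A^0_i$ and $A_i$ are the coefficients of $dx_i$. Its volume is a
constant multiple of $\Lb^n$, and the $E_j$ are divergence-free. The
only non-zero brackets are
\[
[E_1,E_2]=\ep^{-1}E_3,\qquad
[E_i,E_3]=\omega(\ep)^{-1}\sum_k(\partial_iF_k)E_{3+k}\quad(i=1,2).
\]
By Proposition \ref{prop:field}(2), the structure functions are at most
$C\ep^{-1}$ and their derivatives along the frame at most $C\ep^{-2}$.
Hence the sectional curvature satisfies
\begin{equation} \label{eq:sec}
|\sec|\le C\ep^{-2}.
\end{equation}
If $\ep=0$, then $d$ is the Carnot-Carath\'eodory distance of $E_1,E_2$.

For $p=(x^0,y^0,z^0)$ and $r>0$, define a homeomorphism
$\Psi_{p,r}(x,y,z)=(\tilde x,\tilde y,\tilde z)$ of $\R^n$ by
\begin{gather*}
\tilde x:=\frac{x-x^0}{r},\qquad
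\tilde y:=\frac1{r^2}\Bigl(y-y^0-\int_{[x^0,x]}A^0\Bigr),\\
\tilde z:=\frac1{r^2\omega(r)}
\Bigl(z-z^0-\int_{[x^0,x]}A-r^2\tilde y\,F(x^0)\Bigr),
\end{gather*}
where $[x^0,x]$ is the segment. It sends $p$ to $o$ and, by Fubini's
theorem, divides $\Lb^n$ by $r^{2n-2}\omega(r)^m$.

\begin{lem}[Rescaling] \label{lem:rescale}
$\Psi_{p,r}$ is an isometry from $(\R^n,d/r)$ onto $X_{\tilde\D}$ for a
datum $\tilde\D$ with $\tilde\omega=\omega(r\,\cdot)/\omega(r)$ and
$\tilde\ep=\ep/r$.
\end{lem}

\begin{proof}
Put $\tilde S:=S/r$ and $\tilde b_{s/r}:=b_s(x^0/s+\cdot)$. The field of
$\tilde\D$ is $\tilde F(\tilde x)=(F(x)-F(x^0))/\omega(r)$. Let first
$\ep>0$. For a smooth $1$-form $\Omega$ on the plane,
$\Omega-d\int_{[x^0,x]}\Omega$ is the unique smooth primitive of
$d\Omega$ that vanishes in the radial direction from $x^0$. It follows
that
\[
d\tilde y-\tilde A^0=\frac{dy-A^0}{r^2},\qquad
d\tilde z-\tilde A=\frac{(dz-A)-F(x^0)(dy-A^0)}{r^2\omega(r)}.
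\]
For $\ep=0$ these identities, integrated along Lipschitz curves, follow
by truncation. Thus $\Psi_{p,r}$ matches the solutions of \eqref{eq:adm}
for $\D$ with those for $\tilde\D$, dividing $(\dot\gamma,v,w)$ by $r$.
\end{proof}

Put $\Bx(r):=\{|x|\le r,\ |y|\le r^2,\ |z|\le r^2\omega(r)\}$.

\begin{lem} \label{lem:box}
For $r>0$ we have $\Bx(r)\subset B(o,Cr)$. If $r\ge\ep$, we also have
$B(o,r)\subset\Bx(Cr)$.
\end{lem}

\begin{proof}
Applying $\Psi_{o,r}$, we may assume $r=1$. The second inclusion follows
from \eqref{eq:A}, \eqref{eq:adm} and Proposition \ref{prop:field}(1).

The curves $t\mapsto(tx,y,z)$ are horizontal, and the translations in
$(y,z)$ preserve $d$. For the first inclusion it thus suffices to show
that $d(o,(0,y,z))\le C$ whenever $|(y,z)|\le c$. If $L\lambda\ep>1$, the
vertical segment has length at most
$|y|/\ep+|z|/(\ep\omega(\ep))\le C$.

Assume $L\lambda\ep\le1$. By Proposition \ref{prop:field}(3) there are
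points $x_0,\dots,x_m$ in the unit disc at which the values of $F$ are
$c$-independent. For $a=(a_0,\dots,a_m)\in\R^{m+1}$, let $u_k(a)$ be the
mean of $F$ over the disc of center $x_k$ and area $|a_k|$, and let
$\mathsf M(a)$ be the matrix with columns $(1,u_k(a))$. It is continuous
in $a$. By Proposition \ref{prop:field}(1) there is a constant $c_1>0$
with $|\mathsf M(a)^{-1}|\le C$ for $|a|\le c_1$. Consider the loop
which, for each $k$ in turn, goes from $0$ straight to the boundary of
the $k$-th disc, runs around it in the direction given by the sign of
$a_k$, and returns the same way. It has length at most $C$, and by
Stokes' theorem its horizontal lift from $o$ ends at
$(0,\mathsf M(a)a)$. If $|(y,z)|$ is smaller than a constant, the map
$a\mapsto\mathsf M(a)^{-1}(y,z)$ sends the ball $\{|a|\le c_1\}$ into
itself. Brouwer's theorem gives a fixed point, and hence the required
curve.
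\end{proof}

By the two lemmas, $d$ is a proper length distance inducing the usual
topology, so that $X_\D$ is geodesic. They also give
\begin{equation} \label{eq:vol}
c\le\frac{\Lb^n(B(p,r))}{r^{2n-2}\omega(r)^m}\le C
\qquad\text{for all $p$ and all positive $r\ge\ep$}.
\end{equation}

\begin{lem}[Compactness] \label{lem:cpt}
Let $\D_i$ be data with $0\le\ep_i\to0$.
\begin{enumerate}
\item There is a datum $\D$ with $\ep=0$ such that, along a
subsequence, $\omega_i\to\omega$ and $F_i\to F$ locally uniformly.
\item If $F_i\to F$ locally uniformly for a datum $\D$ with $\ep=0$,
then $d_i\to d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): Write $S_i=\{s_i\lambda^j\}$ with $s_i\in[1,\lambda]$. Pass to a
subsequence along which $\omega_i$, $s_i$ and, for each $j$, the map of
index $s_i\lambda^j$ converge. The limits form a datum, and $F_i\to F$
because the series converge at a uniform rate.

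(2): The forms $A$ of the $\D_i$ converge locally uniformly to that of
$\D$. This has the following consequence.
\begin{itemize}
\item[($*$)] Let $\sigma_i:[0,T]\to\R^n$ be $\D_i$-admissible curves
with $\sigma_i(0)$ bounded and with speed at most $\ell_i$, where
$\ell_i\to\ell$. Then a subsequence converges uniformly to a
$\D$-admissible curve of speed at most $\ell$.
\end{itemize}
Indeed, we may assume that $\gamma_i\to\gamma$ uniformly and
$\dot\gamma_i\to\dot\gamma$ weakly$^*$ in $L^\infty$, and we can then
pass to the limit in the integrated form of \eqref{eq:adm}.

By Lemma \ref{lem:box}, the $d_i$-balls $B(o,R)$ lie in a common compact
set. For $p,q$ in a given compact set, $|\Psi_{p,1}(q)|$ is at most a
fixed multiple of $|p-q|$, for any datum. Also, $\Bx(r)$ contains the
Euclidean ball of radius $r^3$ if $r\le1$. So $d_i(p,q)$ is at most a
fixed multiple of $|p-q|^{1/3}$, and it suffices to prove pointwise
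convergence. From ($*$) we get $d\le\liminf d_i$. Conversely, take a
$\D$-admissible curve from $p$ to $q$, and lift its projection to a
$\D_i$-horizontal curve from $p$. The lift has the same speed, and its
endpoint tends to $q$. Hence $\limsup d_i\le d$.
\end{proof}

Note that a unit speed minimal geodesic is an admissible curve of speed
one also when $\ep=0$. To see this, join consecutive points of finer and
finer subdivisions by almost shortest admissible curves, and apply
($*$) with $\D_i=\D$.

\section{Laplacian Comparison Theorem} \label{sec:lap}

This section is devoted to the following estimate. In contrast to
\eqref{eq:sec}, it is uniform in $\ep$.

\begin{thm}[Laplacian Comparison Theorem] \label{thm:lap}
There is a number $N\ge n$, depending only on $m$, $\alpha$ and $\beta$,
such that for every datum $\D$ with $\ep>0$ and every $p\in X_\D$,
\[
\Delta(r_p^2/2)\le N\qquad\text{on $X_\D\setminus\Cut_p$}.
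\]
\end{thm}

We need three lemmas on geodesics. For $h=(h_0,h')\in\R\times\R^m$ we
write
\[
H(x):=h_0+\langle h',F(x)\rangle .
\]
The first lemma expresses the absence of abnormal curves.

\begin{lem} \label{lem:abn}
Let $\ep=0$ and let $\gamma:[0,T]\to\R^2$ be a non-constant Lipschitz
curve. If $H(\gamma)\dot\gamma=0$ almost everywhere, then $h=0$.
\end{lem}

\begin{proof}
On a component of the open set $\{H(\gamma)\ne0\}$, the curve $\gamma$
is constant, and so is $H(\gamma)$. Such a component is therefore also
closed and equals $[0,T]$, which is impossible. Thus $H(\gamma)\equiv0$.

Take $t_0\in(0,T)$ at which $\dot\gamma(t_0)$ exists and is not zero.
As $r\to0$, the tangent segment of length $r$ at $\gamma(t_0)$ lies
within distance $o(r)$ of the curve. By Proposition
\ref{prop:field}(1), on this segment
$|H|\le C|h'|\,\omega(o(r))=o(\omega(r))$. By Proposition
\ref{prop:field}(3), the oscillation of $H$ on it is at least
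$c|h'|\omega(r)$. Hence $h'=0$, and then $h_0=0$.
\end{proof}

For Lipschitz maps $\gamma,\eta:[0,T]\to\R^2$ and
$\gamma_\tau:=\gamma+\tau\eta$, integration by parts gives
\begin{equation} \label{eq:first}
\frac{d}{d\tau}\int_{\gamma_\tau}A
=\int_0^TF(\gamma_\tau)\,(\eta\wedge\dot\gamma_\tau)\,dt
+\bigl[A_{\gamma_\tau}(\eta)\bigr]_{t=0}^{t=T}.
\end{equation}
For $\ep=0$ this follows by truncation, after integrating in $\tau$.
The same formula holds for $A^0$ with $F$ replaced by $1$.

\begin{lem} \label{lem:EL}
Let $\sigma:[0,T]\to X_\D$ be a unit speed minimal geodesic. Its
projection $\gamma$ is of class $C^2$, and there is $h$ such that
\begin{equation} \label{eq:EL}
v=\ep H(\gamma),\qquad w=\ep\omega(\ep)h',\qquad
\ddot\gamma=H(\gamma)J\dot\gamma-\ep v\,\nabla H(\gamma),
\end{equation}
where the last term is omitted if $\ep=0$.
\end{lem}

\begin{proof}
The triple $(\gamma,v,w)$ minimizes
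$\frac12\int(|\dot\gamma|^2+v^2+|w|^2)\,dt$ among all triples with the
same endpoints of $\gamma$ and the same values of
\[
\int_\gamma A^0+\ep\int v\,dt\qquad\text{and}\qquad
\int_\gamma A+\ep\int vF(\gamma)\,dt+\ep\omega(\ep)\int w\,dt .
\]
By \eqref{eq:first}, these $m+1$ constraints are of class $C^1$ on every
finite-dimensional affine family of triples. Their differentials are
linearly independent. For $\ep>0$ this is seen by varying $v$ and $w$,
and for $\ep=0$ it is Lemma \ref{lem:abn}. The Lagrange multiplier rule
gives $h$ satisfying the first two equations and
\[
\int\langle\dot\gamma,\dot\eta\rangle\,dt
=\int\bigl\{H(\gamma)\,\eta\wedge\dot\gamma
+\ep v\langle\nabla H(\gamma),\eta\rangle\bigr\}\,dt
\]
for all smooth $\eta$ vanishing at $0$ and $T$. This is the third
equation in the weak sense. It shows first that $\dot\gamma$ is
continuous, and then that $\ddot\gamma$ is.
\end{proof}

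\begin{lem} \label{lem:bound}
There is $\ep_0>0$, depending only on $m,\alpha,\beta$, with the
following property. If $0\le\ep\le\ep_0$ and $\sigma:[0,1]\to X_\D$ is a
unit speed minimal geodesic from $o$, then
\[
|v|+|w|\le C\ep,\qquad 1/2\le|\dot\gamma|\le1,\qquad|\ddot\gamma|\le C.
\]
\end{lem}

\begin{proof}
Since $|v|\le1$, Proposition \ref{prop:field}(2) bounds the last term of
\eqref{eq:EL} by $C|h|\omega(\ep)$. Also $|H(\gamma)|\le C|h|$ and
$|\dot\gamma|^2=1-v^2-|w|^2$. So it suffices to show that $|h|\le C$ for
small $\ep$.

If this is false, there are data $\D_i$ with $\ep_i\to0$ and geodesics
$\sigma_i$ as in the statement whose multipliers satisfy
$|h^i|\to\infty$. By Lemma \ref{lem:cpt} and ($*$), we may assume that
$F_i\to F$, $d_i\to d$ and $\sigma_i\to\sigma$, where $\sigma$ is
admissible for a datum with $\ep=0$. We may also assume that
$h^i/|h^i|$ tends to a unit vector $h$. As $d(\sigma(0),\sigma(1))=1$
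and $\sigma$ is horizontal, its projection $\gamma$ is not constant.
Divide the third equation of \eqref{eq:EL} for $\sigma_i$ by $|h^i|$.
The left-hand side tends to zero as a distribution, the last term tends
to zero uniformly, and the remaining term tends weakly$^*$ to
$H(\gamma)J\dot\gamma$. So $H(\gamma)\dot\gamma=0$, contrary to Lemma
\ref{lem:abn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lap}]
At $p$ the left-hand side equals $n$. Let $q\notin\Cut_p\cup\{p\}$.
The quantity $\Delta(r_p^2/2)(q)$ does not change when the metric is
multiplied by a constant. By Lemma \ref{lem:rescale} we may thus assume
that $p=o$ and $d(o,q)=1$. Put $f:=r_o^2/2$, which is smooth near $q$.
If $\ep\ge\ep_0$, then $\Delta f(q)\le C$ by \eqref{eq:sec} and the
classical Laplacian comparison. So we assume $\ep\le\ep_0$, and we are
free to replace $\ep_0$ with a smaller constant. Let
$\sigma:[0,1]\to X_\D$ be the minimal geodesic from $o$ to $q$, with
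$(\gamma,v,w)$ as in Lemma \ref{lem:bound}.

We first choose variations of $\gamma$ that control the coordinates
$(y,z)$. Let $0<\rho<1/2$ and suppose $L\lambda\ep\le\rho/2$.
Proposition \ref{prop:field}(3) gives $t_0,\dots,t_m\in[0,\rho]$ such
that the points $F(t_k\dot\gamma(0))$ are $c\,\omega(\rho)$-independent.
Take nonnegative functions $\chi_k\in C_0^\infty(0,1)$ of integral one,
supported within $\rho^2$ of $t_k$, whose $C^1$ norms are bounded in
terms of $\rho$. On the support of $\chi_k$ we have
$|\gamma(t)-t_k\dot\gamma(0)|\le C\rho^2$. Hence the averages
$u_k:=\int_0^1\chi_kF(\gamma)\,dt$ satisfy
\[
|u_k-F(t_k\dot\gamma(0))|\le C\omega(\rho^2)\le C\rho^\alpha\omega(\rho).
\]
We fix a small constant $\rho$, and decrease $\ep_0$ accordingly, so
that $u_0,\dots,u_m$ are $c$-independent.

The vector field $\nu:=-J\dot\gamma/|\dot\gamma|^2$ satisfies
$\nu\wedge\dot\gamma=1$ and $|\nu|+|\dot\nu|\le C$. For
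$a=(\xi,a_0,\dots,a_m)\in\R^2\times\R^{m+1}=\R^n$, put
\[
\eta_a(t):=t\,\xi+\sum_{k=0}^ma_k\chi_k(t)\nu(t).
\]
Consider the admissible curve from $o$ with projection $\gamma+\eta_a$
and with the same functions $v,w$ as $\sigma$. Let $\Theta(a)$ be its
endpoint and
$\mathcal E(a):=\frac12\int_0^1(|\dot\gamma+\dot\eta_a|^2+v^2+|w|^2)\,dt$
its energy. Both are smooth in $a$, and
\begin{equation} \label{eq:support}
f\circ\Theta\le\mathcal E,\qquad\text{with equality at $a=0$}.
\end{equation}
We claim that, at $a=0$,
\begin{equation} \label{eq:claim}
|D\mathcal E|+|D^2\mathcal E|+|D\Theta|+|D^2\Theta|+|(D\Theta)^{-1}|\le C.
\end{equation}

The bounds on the derivatives are clear for $\mathcal E$ and for the
$x$- and $y$-components of $\Theta$, which are polynomials of degree at
most two with bounded coefficients. Up to a constant, the $z$-component
is
\[
\int_{\gamma+\eta_a}A+\ep\int_0^1vF(\gamma+\eta_a)\,dt.
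\]
Since $|v|\le C\ep$, Proposition \ref{prop:field}(2) shows that the
first derivatives of the second summand are at most $C\ep\omega(\ep)$,
and its second derivatives at most $C\omega(\ep)$. The first derivatives
of the first summand are bounded by \eqref{eq:first}. For its second
derivatives, let $|a|=1$ and $\eta:=\eta_a$. Differentiating
\eqref{eq:first}, we obtain
\[
\frac{d^2}{d\tau^2}\Big|_{\tau=0}\int_{\gamma+\tau\eta}A
=\int_0^1DF(\gamma)\,\psi\,dt
+\int_0^1F(\gamma)\,(\eta\wedge\dot\eta)\,dt
+(\partial_\xi A)_{\gamma(1)}(\xi),
\]
where $\psi:=(\eta\wedge\dot\gamma)\,\eta$. By Lemma \ref{lem:bound} we
have $|\psi|+|\dot\psi|\le C$, so that the first term is bounded by
Proposition \ref{prop:field}(4). The other two are bounded by
Proposition \ref{prop:field}(1) and \eqref{eq:A}. Finally, $D\Theta(0)$
is block triangular. One diagonal block is the identity of $\R^2$, and
by \eqref{eq:first} the other has the columns $(1,u_k+O(\ep))$.
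The inverse is therefore bounded if $\ep_0$ is small enough, and
\eqref{eq:claim} is proved.

Let $Df$ and $D^2f$ denote the derivatives of $f$ at $q$ in the
coordinates of $\R^n$. From \eqref{eq:support} we get, at $a=0$,
\[
Df\circ D\Theta=D\mathcal E,\qquad
D^2f(D\Theta\,\cdot,D\Theta\,\cdot)\le D^2\mathcal E-Df\circ D^2\Theta.
\]
By \eqref{eq:claim}, it follows that $|Df|\le C$ and
$D^2f(\zeta,\zeta)\le C|\zeta|^2$ for all $\zeta\in\R^n$. As the
orthonormal frame is divergence-free,
\[
\Delta f=\sum_{j=1}^nE_jE_jf
=\sum_{j=1}^n\bigl\{D^2f(E_j,E_j)+Df(D_{E_j}E_j)\bigr\},
\]
where $D_{E_j}E_j$ is the Euclidean derivative. At $q$ the Euclidean
norms of the $E_j$ are at most $C$. The vector $D_{E_j}E_j$ vanishes for
$j\ge3$, and for $j=1,2$ it is bounded by \eqref{eq:A}. Hence
$\Delta f(q)\le C$, which proves the theorem.
\end{proof}

\section{Fractal Limit Theorem} \label{sec:limit}

Before proving Theorem \ref{thm:main}, we establish the remaining
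properties of the spaces $X_\D$.

\begin{prop} \label{prop:nb}
If $\ep=0$, then $X_\D$ is non-branching.
\end{prop}

\begin{proof}
Let $\gamma$ and $\tilde\gamma$ be the projections of two unit speed
minimal geodesics on $[0,T]$ which agree near $0$. A horizontal curve is
determined by its projection and its initial point, so it suffices to
show $\gamma=\tilde\gamma$. Suppose that the maximal interval $[0,t_0]$
on which they agree has $t_0<T$. By \eqref{eq:EL} and Lemma
\ref{lem:abn} on $[0,t_0]$, the two multipliers $h$ are equal. Write
$\dot\gamma=(\cos\vartheta,\sin\vartheta)$, so that
$\dot\vartheta=H(\gamma)$, and define $\tilde\vartheta$ likewise with
$\tilde\vartheta(t_0)=\vartheta(t_0)$.

Put $\eta:=\tilde\gamma-\gamma$ and
$\delta:=\max_{[t_0,t_0+r]}|\dot\eta|$. For small $r$, all the curves
$\gamma+\tau\eta$ with $0\le\tau\le1$ satisfy \eqref{eq:regular} with
$K=1$ on $[t_0,t_0+r]$. For a truncation $F'$ of $F$ we have
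$F'(\tilde\gamma)-F'(\gamma)=\int_0^1DF'(\gamma+\tau\eta)\,\eta\,d\tau$.
Applying Proposition \ref{prop:field}(4) with $\psi=\eta$ and letting
$F'\to F$, we obtain
\[
|\tilde\vartheta(t)-\vartheta(t)|
\le|h'|\,\Bigl|\int_{t_0}^t\bigl(F(\tilde\gamma)-F(\gamma)\bigr)du\Bigr|
\le C|h'|\,\omega(r)\,r\,\delta
\]
for $t_0\le t\le t_0+r$. Thus $\delta\le C|h'|\omega(r)r\delta$. For
small $r$ this gives $\delta=0$, contradicting the maximality of $t_0$.
\end{proof}

\begin{prop} \label{prop:hilb}
If $\ep=0$, then $X_\D$ is infinitesimally Hilbertian.
\end{prop}

\begin{proof}
The fields $E_1,E_2$ are locally Lipschitz and divergence-free. Put
$|Ef|^2:=(E_1f)^2+(E_2f)^2$. The lower semi-continuous envelope
$\mathcal Q$ in $L^2$ of the quadratic form $\int|Ef|^2d\Lb^n$ on
$C_0^\infty(\R^n)$ is again a quadratic form. We show that it is the
Cheeger energy.

A function $f\in C_0^\infty(\R^n)$ is $d$-Lipschitz with
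$\lip f\le|Ef|$, as one sees by differentiating along admissible curves.
So the Cheeger energy is at most $\mathcal Q$. Conversely, let $f$ be
$d$-Lipschitz with compact support. For a unit vector $\xi\in\R^2$, the
flow of $\xi_1E_1+\xi_2E_2$ preserves $\Lb^n$ and has unit speed orbits.
Taking difference quotients along it, we find that the distributional
derivatives satisfy $\xi_1E_1f+\xi_2E_2f\le\lip f$ almost everywhere.
Hence $|Ef|\le\lip f$. By Friedrichs' lemma \cite{Fr}, which holds for
locally Lipschitz coefficients, the Euclidean mollifications $f_j$ of
$f$ satisfy $f_j\to f$ and $E_if_j\to E_if$ in $L^2$. Therefore
$\mathcal Q(f)\le\int(\lip f)^2d\Lb^n$, and the reverse inequality
follows.
\end{proof}

\begin{prop} \label{prop:line}
For any datum, the straight lines of $X_\D$ are exactly the horizontal
lifts of the straight lines of $\R^2$. Each of them is the image of a
line $\{q\}\times\R$ under a measure-preserving homeomorphism
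$\R^{n-1}\times\R\to X_\D$ which maps all such lines to straight lines.
However, $X_\D$ is not isometric to a product $X'\times\R$.
\end{prop}

\begin{proof}
The horizontal lifts are straight lines because the projection to $\R^2$
is $1$-Lipschitz. Conversely, let $\sigma$ be a straight line. Lemma
\ref{lem:bound}, applied after $\Psi_{\sigma(t),r}$, gives
$|\ddot\gamma(t)|\le C/r$ and $|v(t)|+|w(t)|\le C\ep/r$ for all large
$r$. So $\sigma$ is horizontal and $\gamma(t)=x+t\xi$ with $|\xi|=1$.
The required homeomorphism is given by the flow of $\xi_1E_1+\xi_2E_2$
starting from the hyperplane $\xi^\perp\times\R^{m+1}$.

Suppose that $X_\D$ is isometric to $X'\times\R$. Then there is a
straight line $\sigma$, with projection $x+t\xi$, such that through
every point there passes a straight line $\sigma'$ with
$d(\sigma(t),\sigma'(t))$ constant. The projection of $\sigma'$ must be
of the form $x'+t\xi$, and we can choose $\sigma'$ so that
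$(x'-x)\wedge\xi\ne0$. The $y$-coordinate of
$\Psi_{\sigma(t),1}(\sigma'(t))$ is
\[
y(\sigma'(t))-y(\sigma(t))-\tfrac12(x+t\xi)\wedge(x'+t\xi).
\]
Its derivative in $t$ is $(x'-x)\wedge\xi$, so that it is unbounded.
This contradicts Lemmas \ref{lem:rescale} and \ref{lem:box}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $m:=n-3$ and define $\alpha$, $\beta$ and $\omega$ by
\[
Q_-=2n-2+m\alpha,\qquad Q_+=2n-2+m\beta,\qquad
V(r)=r^{2n-2}\omega(r)^m.
\]
The assumptions say exactly that $3/4<\alpha\le\beta<1$ and that
$\omega$ is a gauge. Let $\D$ be any datum with this gauge and with
$\ep=0$, and put $X:=X_\D$. Then (1) is \eqref{eq:vol}.

Let $\D_i$ be obtained from $\D$ by replacing $\ep$ with $1/i$. The
spaces $X_{\D_i}$ are complete Riemannian manifolds, and they satisfy
$\MCP(0,N)$ by Theorem \ref{thm:lap} and Lemma \ref{lem:crit}. Lemma
\ref{lem:cpt}(2) gives $d_i\to d$, and (2) follows from Lemma
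\ref{lem:stab}. Property (3) is contained in Propositions \ref{prop:nb}
and \ref{prop:hilb}.

Consider a tangent cone of $X$ along $r_i\to0$. By Lemmas
\ref{lem:rescale} and \ref{lem:cpt}, it is isometric to $X_{\D'}$, where
$\D'$ is a datum with $\ep=0$ whose gauge is a limit point of
$\omega(r_i\,\cdot)/\omega(r_i)$. By \eqref{eq:vol}, each ball of radius
$r\le1$ in $X_{\D'}$ has measure between $cr^{Q_+}$ and $Cr^{Q_-}$.
So the Hausdorff dimension lies in $[Q_-,Q_+]$. The rest of (4) is
Proposition \ref{prop:line}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:dim}, \ref{cor:tangent} and
\ref{cor:mfd}]
For $27/4<Q<7$, apply Theorem \ref{thm:main} with $n=4$, $Q_\pm=Q$ and
$V(r)=r^Q$. A non-integer $Q>15$ can be written as $Q_0+j$ with
$15<Q_0<16$ and an integer $j\ge0$. Let $X$ be given by the theorem for
$n=7$ and $V(r)=r^{Q_0}$. The product $X\times\R^j$ is Ahlfors
$Q$-regular and non-branching. It is infinitesimally Hilbertian by the
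proof of Proposition \ref{prop:hilb}, with the coordinate fields of
$\R^j$ added to $E_1,E_2$. It is the limit of the Riemannian products
$X_{\D_i}\times\R^j$, on which $\Delta(r_p^2/2)\le N+j$. So these
manifolds and their limit satisfy $\MCP(0,N+j)$. In both cases every
tangent cone has Hausdorff dimension $Q$, whereas that of a
finite-dimensional normed space or a Carnot group is an integer. This
proves Corollary \ref{cor:dim}.

For Corollary \ref{cor:tangent}, let $Q_i$ be a sequence in $[Q_-,Q_+]$
that has every point of this interval as a limit point. Choose $r_i\to0$
so that the intervals $[r_i/i,\,ir_i]$ are disjoint and shrink to zero.
Let $\log V$ be the continuous piecewise linear function of $\log r$
with $V(1)=1$ whose slope is $Q_i$ on the $i$-th interval and $Q_-$
elsewhere, and let $X$ be the corresponding space. Along a subsequence
with $Q_i\to Q$ we have $V(r_ir)/V(r_i)\to r^Q$. By the proof of the
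theorem and \eqref{eq:vol}, any tangent cone along this subsequence, at
any point, is Ahlfors $Q$-regular.

For Corollary \ref{cor:mfd}, take a datum with $\ep=1$ and
$\omega(r)=r^\alpha$, where $Q=2n-2+m\alpha$. The Riemannian volume of
$X_\D$ is then $\Lb^n$, and the assertions follow from \eqref{eq:sec},
\eqref{eq:vol}, Theorem \ref{thm:lap} and Lemma \ref{lem:crit}.
\end{proof}

\end{document}
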